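\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{parrafo}[theorem]{\unskip}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

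\title[Giraud's normal form in large characteristic]{Giraud's normal form and the multiplicity of radicial coverings in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a variety of dimension $d$ over an algebraically closed field of characteristic $p>(200\,d^5\,d!)^d$. We prove that a rational function on $V$ that is not a $p$-th power becomes a monomial modulo $p$-th powers, \'etale locally, on a smooth modification of $V$. This normal form was obtained by Giraud for $d=2$ and by Cossart for $d=3$. We deduce that a finite radicial covering of $V$ of any degree $n>1$ has no point of multiplicity $n$ after passing to a suitable smooth modification of $V$ and normalizing.

Both results follow from a reduction theorem for $p$-closed vector fields. To prove it, we apply Albanese's method of projections to two linear systems of different degrees, one of which consists of first integrals. This gives a fibration in curves, compatible with the vector field, whose local monodromy is tame.
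\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $k$ be an algebraically closed field of characteristic $p>0$. Varieties are integral and quasi-projective over $k$. Consider a smooth variety $V$ of dimension $d$, a regular function $f$ on $V$ that is not a $p$-th power, and the radicial covering $X\to V$ with equation $T^p=f$. The covering does not change when a $p$-th power is added to $f$. If $f$ is a monomial modulo $p$-th powers, the normalization of $X$ has toric singularities, and the study of its multiplicity is combinatorial. Giraud's problem asks whether a modification of $V$ always leads to this situation. The answer is known in low dimension.

\begin{theorem}[Giraud \cite{Gir1}, Cossart \cite{Cos}]\label{thm:known}
If $d\le 3$, there is a projective birational morphism $V'\to V$, with $V'$ smooth, such that \'etale locally on $V'$ we have $f=u^p+x_1^{a_1}\cdots x_d^{a_d}$. Here $x_1,\dots,x_d$ are coordinates, and some $a_i$ is prime to $p$.
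\end{theorem}

We extend this theorem to every dimension $d$ when $p$ exceeds a bound that depends only on $d$. The covering is inseparable however large $p$ is, so the phenomena specific to positive characteristic remain. In particular, an embedded resolution of the divisor of $f$ does not give the normal form.

\begin{example}
Let $p>2$ and $f=x^{p-2}y(y-x)$. One blowup gives the divisor of $f$ normal crossings. In the chart $y=xy_1$ we find
\[
f=x^py_1(y_1-1)=(-x/4)^p+x^p(y_1-1/2)^2 .
\]
At the point $x=0$, $y_1=1/2$, the normal form involves the curve $y_1=1/2$, which is not part of the divisor of $f$. In general, wherever all exponents of a monomial are divisible by $p$, the accompanying unit poses the original problem again.
\end{example}

Sulca and Villamayor \cite{SV} study an arbitrary finite radicial covering $X\to V$ of a regular variety. If the generic rank is $n$, then the multiplicity of $X$ is at most $n$, and the set $F_n(X)$ of points of multiplicity $n$ is closed. They construct invariants that do not increase under suitable blowups, with the aim of eventually making $F_n(X)$ empty. We will see that the normal form achieves this aim birationally, for coverings of every degree.

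Our approach uses the vector field $\partial/\partial T$ on $X$. We look for a transcendence basis of $k(X)$ in which all elements but one are first integrals of this field, and over which the ramification is tame. The next example shows both the difficulty and the count that overcomes it.

\begin{example}\label{ex:count}
Let $D=\sum x_i\,\partial/\partial x_i$ on $\Aff^d$. The polynomial first integrals are spanned by the monomials of degree divisible by $p$. Hence a finite map $\Aff^d\to\Aff^d$ having a first integral among its coordinates has local degree at least $p$ at the origin.

On the other hand, the first integrals of degree at most $l$ form a space of dimension about $l^d/(p\,d!)$. So do all the polynomials of degree at most $m=lp^{-1/d}$. One polynomial of the second kind and $d-1$ of the first have B\'ezout number $ml^{d-1}$, which is about $d!\,p^{1-1/d}$ times this dimension. Albanese's method will convert such a ratio into a bound for local degrees on another birational model. The ratio is unbounded, but it is eventually much smaller than $p$.
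\end{example}

\subsection{Content of the Paper}

We set
\[
c(d):=(200\,d^5\,d!)^d .
\]
An \emph{snc pair} is a smooth variety with a reduced divisor whose components are smooth and have normal crossings. Given a variety $V$ and a closed subset $Z\subsetneq V$, an \emph{snc modification} of $(V,Z)$ is an snc pair $(V',E)$ with a projective morphism $V'\to V$ that maps $V'\setminus E$ isomorphically onto an open subset of $V\setminus Z$. In the following statements the given varieties may be singular.

\begin{theorem}\label{thm:giraud}
Let $V$ be a variety of dimension $d$, let $Z\subsetneq V$ be closed, and let $f\in k(V)\setminus k(V)^p$. If $p>c(d)$, then there is an snc modification $(V',E)$ of $(V,Z)$ with the following properties. Let $P\in V'$ be a closed point, and let $x_1,\dots,x_r$ be local equations of the components of $E$ through $P$.
\begin{enumerate}[(1)]
\item We have
\[
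f=u^p+x_1^{a_1}\cdots x_r^{a_r}\,w,\qquad u\in k(V),\quad a_i\in\mathbb Z,\quad w\in\cO_{V',P},
\]
and one of the following holds:
\begin{enumerate}[(a)]
\item some $a_i$ is prime to $p$, and $w$ is a unit;
\item all $a_i$ are divisible by $p$, and $x_1,\dots,x_r,w$ is part of a regular system of parameters.
\end{enumerate}
The exponent $a_i$ depends only on the corresponding component of $E$. If $f$ is regular at $P$, then so is $u$, and all $a_i\ge0$.
\item The remainders $b_i\in\{0,\dots,p-1\}$ of the $a_i$ modulo $p$ satisfy $b_1+\dots+b_r<p$.
\end{enumerate}
\end{theorem}

In case (a) the unit can be absorbed into a coordinate on an \'etale neighborhood, so (1) gives the normal form of Theorem \ref{thm:known}. The next result places no restriction on the degree or on the exponent of the covering.

\begin{theorem}\label{thm:mult}
Let $X\to V$ be a finite surjective radicial morphism of varieties of dimension $d$, of generic rank $n>1$. If $p>c(d)$, then there is a projective birational morphism $V'\to V$, with $V'$ smooth, such that the normalization $X'$ of $V'$ in $k(X)$ has multiplicity at most $n(1-1/p)$ at every closed point. In particular, $F_n(X')=\emptyset$.
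\end{theorem}

A $k$-derivation $D$ of a function field $K$ is \emph{$p$-closed} if $D^p\in KD$. We derive both theorems from the following one.

\begin{theorem}\label{thm:fields}
Let $X$ be a variety of dimension $d$, let $Z\subsetneq X$ be closed, and let $D\ne0$ be a $p$-closed derivation of $k(X)$. If $p>c(d)$, then there is an snc modification $(X',E)$ of $(X,Z)$ on which $k(X)D\cap T_{X'}(-\log E)$ is a subbundle of $T_{X'}(-\log E)$. At every closed point of $X'$ there are coordinates in which $D$ is proportional either to $\partial/\partial z_1$ or to $\sum\lambda_iz_i\,\partial/\partial z_i$ with $\lambda_i\in\mathbb F_p$.
\end{theorem}

\begin{remark}
These are birational results. We do not prove that the modifications are compositions of blowups along equimultiple centers, as considered in \cite{SV}, or that they are isomorphisms where the normal form already holds. For $q>p$ we obtain Theorem \ref{thm:mult}, but no normal form modulo $q$-th powers. The method gives nothing for small $p$, and we have not optimized $c(d)$.
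\end{remark}

\subsection{On the Organization of the Paper}

Theorem \ref{thm:fields} is proved by induction on $d$. Section \ref{sec:toroidal} contains the inductive step for a derivation on a ruled variety with a tame horizontal divisor. Section \ref{sec:zeros} shows how the number of simple zeros of a section can drop in a linear family. In Section \ref{sec:albanese} we combine this with Albanese's method to reduce an arbitrary $p$-closed derivation to the ruled case. This is the only place where the size of $p$ matters. The three theorems are proved in Section \ref{sec:proofs}.

\subsection{Historical Remarks}

The normal form and its relation to Jung's condition for radicial coverings come from Giraud \cite{Gir1,Gir2}. Cossart's extension to threefolds \cite{Cos} preceded the resolution theorem of Cossart and Piltant \cite{CP}. The use of $p$-closed vector fields on surfaces goes back to Rudakov and Shafarevich \cite{RS}. Posva \cite{Pos} deduces reduction theorems for $p$-closed foliations in dimension at most three from Theorem \ref{thm:known}. We argue in the opposite direction. For the approach through invariants and permissible blowups, and for the obstacles it meets, see \cite{BV,HP,SV}.

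Perry and Schreieder \cite{PS} have recently announced, with a sketch of proof, resolution of singularities in characteristic large with respect to the dimension. Over an algebraically closed field, Theorem \ref{thm:fields} contains such a resolution statement. We claim no novelty for that consequence, and we do not use their result.

Several of our tools are classical. Projection from bad points is due to Albanese \cite{Alb}, and Abhyankar \cite{Abh} used it to make multiplicities smaller than $p$. The induction through a finite map to a ruled variety follows Bogomolov and Pantev \cite{BP}, in the version with stable rational curves explained by Paranjape \cite{Par}. The blowups of ideals of semi-invariants in Propositions \ref{prop:ruled} and \ref{prop:quotient} are instances of the torification of Abramovich and de Jong \cite{AdJ}. The ingredient specific to our problem is the simultaneous use of the two linear systems of Example \ref{ex:count}.

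\section{Toroidal Pairs and Derivations on Ruled Varieties}\label{sec:toroidal}

In this section $p$ is arbitrary. We first collect the toroidal operations that we need. We then show how a reduction of a derivation on a variety $B$ leads to one on $B\times\PP^1$.

\subsection{Toroidal Operations}

A \emph{model} of a function field $K$ over $k$ is a variety with function field $K$. Inclusions between models are understood to induce the identity of $K$.

\begin{definition}
A finite extension of $K$ is \emph{tame} if it is separable and, in its Galois closure, the inertia groups of all divisorial valuations of $K$ have order prime to $p$. Subextensions and composita of tame extensions are tame.
\end{definition}

\begin{parrafo}\label{toroidal}
A \emph{toroidal pair} $(Y,E)$ is a normal variety with a reduced divisor, \'etale locally isomorphic to a toric variety with its boundary. We set $Y^\circ:=Y\setminus E$. The sheaf $\Omega_Y(\log E)$ of logarithmic differentials is locally free. A rational function is a \emph{monomial} at $y$ if, near $y$, it is regular and invertible outside $E$. A \emph{monomial blowup} is the normalized blowup of a fractional ideal that is \'etale locally generated by monomials.

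A finite group acting faithfully on $(Y,E)$ acts \emph{very tamely} at a closed point $y$ if the stabilizer $G$ of $y$ has order prime to $p$, preserves each branch of $E$ at $y$, and acts trivially on the stratum of $y$ near $y$. In that case there is an equivariant \'etale chart with values in $\Spec k[Q]\times\Aff^s$, on which $G$ acts as a subgroup of the torus of $\Spec k[Q]$. Consequently $G$ is abelian, and every character of $G$ is the character of an element of the monoid $Q$. The chart also shows that very tameness is an open condition, preserved by equivariant monomial blowups.

We use the following facts. For (T1) and (T2) see \cite{Niz}, for (T3) see \cite[\S7]{Ill}, and for (T4) and the preceding paragraph see \cite[Exp.~VI, \S3]{ILO}.
\begin{enumerate}[(T1)]
\item A monomial blowup, with the inverse image of $E$, is a toroidal pair. It is log \'etale over $Y$ and an isomorphism over $Y^\circ$.
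\item Every toroidal pair becomes an snc pair after finitely many monomial blowups.
\item (Abhyankar's lemma.) Let $(Y,E)$ be an snc pair, and let $Y'$ be its normalization in a tame extension. If $Y'$ is \'etale over $Y^\circ$, then it is toroidal and log \'etale over $Y$. If the extension is Galois, its group acts very tamely.
\item The quotient of a toroidal pair by a very tame action is toroidal, and the quotient map is log \'etale.
\end{enumerate}
\end{parrafo}

\begin{parrafo}\label{coefficient}
Let $D\neq0$ be a derivation of $k(Y)$. Its \emph{coefficient ideal} $\cC(D)$ is the fractional ideal obtained by evaluating $\Omega_Y(\log E)$ on $D$. Dually, a nonzero rational $1$-form $\omega$ has a coefficient ideal $\cC(\omega)$. We call $D$ \emph{log nonsingular} if $\cC(D)$ is invertible. This means that $k(Y)D\cap T_Y(-\log E)$ is a subbundle, so it depends only on the line $k(Y)D$.

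Logarithmic differentials, and hence coefficient ideals, pull back under a log \'etale morphism $Y'\to Y$. Thus log nonsingularity passes from $Y$ to $Y'$. It also descends if the morphism is finite. Indeed, take $y'$ over $y$, and choose $\theta\in\cC(D)_y$ generating $\cC(D)\cO_{Y',y'}$. Then $\theta^{-1}\cC(D)_y\subset\cO_{Y',y'}\cap k(Y)=\cO_{Y,y}$, by normality.
\end{parrafo}

\begin{definition}
A nonzero derivation $D$ of $K$ is \emph{resolvable} if, for every model $U$ of $K$, there is a projective snc pair $(Y,E)$ such that $Y^\circ$ is an open subset of $U$ and $D$ is log nonsingular on $(Y,E)$.
\end{definition}

\begin{remark}\label{domination}
Projective models of this kind give modifications. Given $Z\subsetneq V$, embed $V$ in a projective space so that no coordinate vanishes identically on $V$. Let $U\subset V\setminus Z$ be a nonempty open set on which no coordinate vanishes. If $(Y,E)$ is a projective toroidal pair with $Y^\circ$ open in $U$, the ratios of the coordinates are monomials on $Y$. After the monomial blowup of the fractional ideal generated by the ratios with a fixed denominator, $Y$ maps to the closure of $V$. Applying (T2) and taking the inverse image of $V$, we get an snc modification of $(V,Z)$.
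\end{remark}

\subsection{The Inductive Step}

\begin{proposition}\label{prop:ruled}
Let $B$ be a variety with function field $K_B$, and let $D$ be a resolvable derivation of $K_B$. Extend $D$ to $K_B(t)=k(B\times\PP^1)$ by $Dt=0$. Let $\Omega\subset B\times\PP^1$ be a nonempty open set, and assume that the points of $\PP^1_{K_B}$ outside $\Omega$ have residue fields that are tame over $K_B$. Then there is a projective snc pair $(Y,E)$ such that $Y^\circ$ is open in $\Omega$ and $D$ is log nonsingular on $(Y,E)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the base.} Let $t_1,\dots,t_n$ be the distinct finite geometric points of $\PP^1_{K_B}$ outside $\Omega$, together with $0$ and $1$. They generate a tame Galois extension $L$ of $K_B$, with group $\Gamma$. The derivation $D$ extends to $L(t)$ and commutes with $\Gamma$. Let $\Sigma\subset L$ be the finite set of averages
\[
\frac1{|G|}\sum_{\gamma\in G}\gamma t_i,
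\]
where $1\le i\le n$ and $G$ runs through the subgroups of $\Gamma$ of order prime to $p$. It contains the $t_i$.

Shrink $B$ so that it is smooth, $D$ is regular and nowhere zero on $B$, and the normalization of $B$ in $L$ is \'etale. We may assume that on this normalization the $t_i$ are regular, and that the differences $t_i-t_j$ $(i\ne j)$ and the nonzero elements $Da$ $(a\in\Sigma)$ are units. We may also assume that $\Omega$ contains the open subset $\prod(t-t_i)\neq0$ of $B\times\Aff^1$.

Choose a projective snc pair $B_0$, with $B_0^\circ\subset B$, on which $D$ is log nonsingular. Normalize it in $L$. Then perform the monomial blowup of $\prod(1,\rho)$, where $\rho$ runs through the cross-ratios of $t_1,\dots,t_n,\infty$. We obtain a toroidal pair $B_1$ with a very tame action of $\Gamma$. On $B_1$ the ideal $\cC(D)$ is locally generated by a monomial.

\emph{Step 2: the stable curve.} The cross-ratios embed $\overline M_{0,n+1}$ in a product of projective lines \cite{GHP}, so they define a morphism $B_1\to\overline M_{0,n+1}$. Let $Y_0\to B_1$ be the pull-back of the universal curve. Its boundary consists of the marked sections and the inverse image of the boundary of $B_1$. It is a projective toroidal pair with function field $L(t)$, and $\Gamma$ acts on it.

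Consider a toroidal $\Gamma$-model of $L(t)$ over $B_1$. We call a closed point $y$ \emph{good} if the action is very tame at $y$ and, for some $a\in\Sigma$, one of the following holds:
\begin{itemize}
\item[($\alpha$)] $t-a$ is a monomial at $y$, and $\dlog(t-a)$ together with a basis of the logarithmic differentials of $B_1$ forms a basis of the logarithmic differentials at $y$;
\item[($\beta$)] for some local monomial $m$ of $B_1$, the function $s=(t-a)/m$ is regular at $y$, and $ds$ completes such a basis.
\end{itemize}

Let $y\in Y_0$ be a closed point, $b\in B_1$ its image, and $G$ its stabilizer. The group $G$ fixes $b$, so it is abelian of order prime to $p$.

Suppose that $y$ is a node or a marked point of its fiber. Since $G$ fixes the mark $\infty$, it does not exchange the branches of a node. It therefore preserves every branch of the boundary at $y$. The stratum of $y$ is \'etale over that of $b$, so the action is very tame at $y$. There is an $i$ such that $\dlog(t-t_i)$ has residue $\pm1$ at $y$ on the fiber: at a node, take a mark that the node separates from $\infty$. Hence $y$ is good of type ($\alpha$).

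Suppose next that $y$ is an \emph{ordinary} point, that is, a smooth unmarked point of a component $C$ of the fiber. Choose $i,j$ such that $t_i,t_j,\infty$ retract to three distinct points of $C$. Then $(t-t_i)/(t_j-t_i)$ is a relative coordinate at $y$. For $\gamma\in G$, the marks $\gamma t_i$ and $\infty$ retract to distinct points of $C$, so $(\gamma t_i-t_i)/(t_j-t_i)$ is regular at $b$. Let $a$ be the $G$-average of $t_i$, and let $m$ be a $G$-semi-invariant monomial that differs from $t_j-t_i$ by a unit at $b$. Then
\[
s:=(t-a)/m
\]
is a semi-invariant relative coordinate at $y$. Its character $\psi_y$ is the character of $G$ on the cotangent line of the fiber. If $\psi_y$ is trivial, $y$ is good of type ($\beta$). Otherwise $s(y)=0$.

\emph{Step 3: making every point good.} At an ordinary point $y$, let $\cJ_y\subset\cO_{Y_0,y}$ be generated by the semi-invariants of character $\psi_y$. At the other closed points let $\cJ_y$ be the unit ideal. We check that these are the stalks of a coherent ideal $\cJ$.

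Near a node or a marked point the action is very tame, so all the characters $\psi_{y'}$ are trivial. Near an ordinary point $y$, work on a small $G$-stable affine neighborhood. A point $y'$ of it has stabilizer $G'\subset G$, and $\psi_{y'}=\psi_y|_{G'}$. A function that is $G'$-semi-invariant of character $\psi_{y'}$ is a sum of $G$-semi-invariants whose characters agree with $\psi_y$ on $G'$. Every character of $G/G'$ is the character of a semi-invariant that does not vanish at $y'$, as we see by lifting functions from the orbit of $y'$. So the $G$-semi-invariants of character $\psi_y$ generate $\cJ_{y'}$, which proves coherence.

The ideal $\cJ$ is $\Gamma$-invariant and trivial on $Y_0^\circ$. Let $Y_1$ be its normalized blowup, with the inverse image of the boundary. Let $y_1\in Y_1$ be a closed point over an ordinary point $y$ with $\psi_y\ne1$. Near $y$ we have $\cJ=(s,\mu_1,\dots,\mu_l)$, where $l\ge1$ and the $\mu_j$ are monomials of $B_1$ of character $\psi_y$. There are two cases.

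Suppose that $s$ generates $\cJ$ at $y_1$. Adding $\{s=0\}$ to the boundary near $y$ makes the action very tame and the blowup monomial. Near $y_1$ this does not enlarge the boundary, because $s$ divides $\mu_1$. So $Y_1$ is toroidal at $y_1$, and $y_1$ is good of type ($\alpha$).

Otherwise some $\mu_j$ generates $\cJ$ at $y_1$. The corresponding chart is \'etale over the product of a chart of the monomial blowup of $(\mu_1,\dots,\mu_l)$ in $B_1$ with the affine line of coordinate $s/\mu_j$. This coordinate is $G$-invariant. So $Y_1$ is toroidal at $y_1$, and $y_1$ is good of type ($\beta$).

\emph{Step 4: the derivation.} Let $\theta$ be a monomial that locally generates $\cC(D)$ on $B_1$. In case ($\beta$) we have $Ds=-Da/m-s\,Dm/m$, and $\theta$ divides $Dm/m$. Thus the coefficient ideal of $D$ on $Y_1$ is locally
\[
\Big(\theta,\ \frac{Da}{t-a}\Big)\ \text{ in case }(\alpha),\qquad
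\Big(\theta,\ \frac{Da}{m}\Big)\ \text{ in case }(\beta).
\]
Since $Da$ is zero or a monomial, this $\Gamma$-invariant ideal is locally generated by monomials. On its monomial blowup $Y_2$, the derivation $D$ is log nonsingular and the action is very tame. By (T4) and \ref{coefficient}, $D$ is log nonsingular on the toroidal pair $Y_2/\Gamma$. The interior of this pair is the open subset $\prod(t-t_i)\ne0$ of $B_0^\circ\times\Aff^1$, which lies in $\Omega$. We conclude by (T2).
\end{proof}

\section{Simple Zeros in Linear Families}\label{sec:zeros}

Albanese's method controls what happens when linear conditions are imposed on a linear system. The special fibers of a fibration are defined by conditions that are not linear. Proposition \ref{prop:linear} compares the two kinds of conditions, and Lemma \ref{lem:tame} turns a count of simple zeros into tameness.

\subsection{Reduction to Linear Conditions}

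\begin{parrafo}\label{zeros}
Let $Y$ be a smooth quasi-projective $k$-scheme of pure dimension $r\ge1$, and let $\cE$ be a vector bundle of rank $r$ on $Y$. Let $\cT$ be a finite-dimensional vector space with a linear map to $\Gamma(Y,\cE)$. For $T\in\cT$, we write $\ell(T)$ for the total length of the isolated zeros of $T$, and $\sigma(T)$ for the number of \emph{simple} zeros, that is, isolated zeros of length one.

The universal zero scheme $I\subset Y\times\cT$ is locally defined by $r$ equations. So it is flat over $\cT$ at isolated zeros, and it is \'etale exactly at simple zeros. It follows that $\ell$ and $\sigma$ are lower semicontinuous. For an irreducible closed subset $S\subset\cT$, we denote by $\sigma(S)$ the value of $\sigma$ at a general point of $S$. This is the maximum of $\sigma$ on $S$.

If $\cT$ generates $\cE$, then $I$ is a vector bundle over $Y$, of pure dimension $\dim\cT$. All zeros of a general $T$ are then isolated. The length of each is the inseparable degree over $\cT$ of the corresponding component of $I$, so it is either $1$ or at least $p$.
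\end{parrafo}

\begin{lemma}\label{lem:ruling}
There is a closed subset $\Delta\subsetneq\cT$ such that $\sigma=\sigma(\cT)$ outside $\Delta$, and $\Delta$ is a union of linear subspaces of codimension at most $2r$.
\end{lemma}

\begin{proof}
Let $I_a$ run through the irreducible components of $I$ that contain a simple zero. They have dimension $\dim\cT$, each simple zero lies on exactly one of them, and $\sigma(\cT)=\sum_a\deg(I_a/\cT)$.

In the closure of the image of $I_a$ in $Y$, choose a dense open subset $Y_a$ on which the evaluation maps $\cT\to\cE(y)$ have constant rank. Their kernels form an irreducible subset of $I$, which must be the part of $I_a$ over $Y_a$. Taking the closure of the graph of the map from $Y_a$ to a Grassmannian, we find a projective compactification $\overline Y_a$ over which these kernels extend to a subbundle $\overline I_a\subset\overline Y_a\times\cT$.

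Remove from $\overline I_a$ the dense open set of simple zeros lying over $Y_a$, and let $\Delta_a\subset\cT$ be the image of what remains. It is closed and has dimension less than $\dim\cT$. Put $\Delta=\bigcup\Delta_a$. Over $\cT\setminus\Delta$ each $\overline I_a$ is finite \'etale and consists of simple zeros. Hence $\sigma=\sigma(\cT)$ there.

Let $T\in\Delta_a$. If $T$ lies in the fiber of $\overline I_a$ over a point of $\overline Y_a\setminus Y_a$, this fiber is a subspace of codimension at most $r$ contained in $\Delta_a$. Otherwise $T$ has a zero at some $y\in Y_a$ that is not simple. Then $T$ vanishes on a subscheme of $Y$ of length two supported at $y$. The elements of $\cT$ that vanish on this subscheme form a subspace of codimension at most $2r$ contained in $\Delta_a$.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $S\subset\cT$ be an irreducible closed subset of codimension $j$. There is a linear subspace $\Lambda\subset\cT$ of codimension at most $2rj$ such that $\sigma(\Lambda)\le\sigma(S)$.
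\end{proposition}

\begin{proof}
We argue by induction on $j$. If $\sigma(S)=\sigma(\cT)$, as happens for $j=0$, take $\Lambda=\cT$. Otherwise $j\geq 1$ and $S\subset\Delta$. If $\dim\cT\le2r$, take $\Lambda=0$. In the remaining case $\Delta$ is a union of subspaces of codimension exactly $2r$. The subspaces of this codimension that lie in $\Delta$ form a closed subset of a Grassmannian. Choose in it an irreducible closed subset $\Xi$ whose members cover $S$, of minimal dimension.

We claim that $\dim\Xi<2r$. If not, the tautological bundle over $\Xi$ is irreducible of dimension at least $\dim\cT>\dim\Delta$. So every nonempty fiber of its map to $\Delta$ is a closed subset of $\Xi$ of positive dimension, and it meets a hyperplane section of $\Xi$. The members of this hyperplane section cover $S$. As $S$ is irreducible, so do the members of one of its components. This contradicts minimality.

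The set $\{(\Lambda_1,T)\in\Xi\times S:T\in\Lambda_1\}$ has an irreducible component that dominates $S$. Take a point $(\Lambda_1,T)$ of this component with $\sigma(T)=\sigma(S)$. By the claim, its fiber over $\Lambda_1\in\Xi$ contains an irreducible closed set $S_1\subset S\cap\Lambda_1$ through $T$ with $\dim S_1\ge\dim S-2r+1$. Thus $S_1$ has codimension at most $j-1$ in $\Lambda_1$, and $\sigma(S_1)=\sigma(S)$. We apply the inductive hypothesis to $S_1\subset\Lambda_1$.
\end{proof}

\subsection{A Criterion for Tameness}

\begin{lemma}\label{lem:tame}
Let $B$ be a smooth projective variety, and let $I\to B$ be a separated morphism of finite type whose generic fiber is \'etale of degree $n$. Assume that over each closed point of $B$ there are more than $n-p$ points at which $I\to B$ is \'etale. Then the residue fields of the generic fiber are tame over $k(B)$.
\end{lemma}

\begin{proof}
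Let $R$ be the strict henselization of the ring of a divisorial valuation of $k(B)$. It maps to $B$, since $B$ is projective. By lower semicontinuity, the \'etale locus of $I\to B$ has more than $n-p$ points over the closed point of $\Spec R$. They lift to $R$-points, which are distinct over the fraction field of $R$. Hence the inertia group fixes all but fewer than $p$ of the $n$ geometric points of the generic fiber. Its image in the group of permutations of these points therefore has order prime to $p$.
\end{proof}

\section{Albanese's Method Applied to Two Linear Systems}\label{sec:albanese}

In this section $K$ is a function field of dimension $d\ge2$, we assume $p>c(d)$, and $D\neq0$ is a $p$-closed derivation of $K$. Its kernel $K_0$ contains $K^p$, and $[K:K_0]=p$ by Jacobson's correspondence. Our goal is the following reduction to the setting of Proposition \ref{prop:ruled}.

\begin{theorem}\label{thm:tower}
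Let $U$ be a model of $K$. There is a transcendence basis $t_0,\dots,t_{d-1}$ of $K$, with $t_1,\dots,t_{d-1}\in K_0$, for which the following holds. Write $B=(\PP^1)^{d-1}$, with coordinates $t_0,\dots,t_{d-2}$, and take $t_{d-1}$ as the last coordinate of $B\times\PP^1$.
\begin{enumerate}[(1)]
\item $K$ is tame over $k(t_0,\dots,t_{d-1})$.
\item There is a nonempty open set $\Omega\subset B\times\PP^1$ whose normalization in $K$ is \'etale over $\Omega$ and is an open subset of $U$.
\item The points of $\PP^1_{k(B)}$ outside $\Omega$ have residue fields that are tame over $k(B)$.
\end{enumerate}
\end{theorem}

The $t_i$ will be ratios of general members of two linear systems. We attach numbers to each pair of linear systems, choose a pair for which these numbers cannot drop quickly, and then apply Section \ref{sec:zeros}.

\subsection{Numbers Attached to a Pair of Linear Systems}

\begin{parrafo}
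Choose a $p$-basis $y_1,\dots,y_{d-1}$ of $K_0$ over $K^p$ and an element $x\in K\setminus K_0$. Their differentials form a basis of $\Omega_K$, and the partial derivative $\partial_x$ annihilates $K_0$. We shrink $U$ so that it is smooth and affine, with \'etale coordinates $x,y_1,\dots,y_{d-1}$.

Let $V$ be a normal projective variety containing $\Spec(\cO(U)\cap K_0)$ as the complement of an effective ample Cartier divisor $L_0$. Let $X$ be the normalization of $V$ in $K$, and let $L$ be the pull-back of $L_0$. Then $U=X\setminus\operatorname{Supp}L$ and
\[
v:=L^d=p\,L_0^d .
\]

A \emph{pair} $(A,H)$ consists of nonzero finite-dimensional $k$-subspaces $A\subset\cO(U)$ and $H\subset\cO(U)\cap K_0$. We put
\[
\widehat A:=A+xA,\qquad \widehat H:=H+y_1H+\dots+y_{d-1}H\subset K_0,\qquad
\cT(A,H):=\widehat A^{\oplus 2}\oplus\widehat H^{\oplus(2d-2)} .
\]
Elements of $\cT(A,H)$ are written $T=(g,g',h_1,h_1',\dots,h_{d-1},h_{d-1}')$.

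Let $U(A,H)\subset U$ be the complement of the base loci of $A$ and of $H$. Let $X(A,H)$ be the normalized blowup of $X$ along the product of the fractional ideals generated by $\widehat A$ and $\widehat H$. It contains $U(A,H)$ as an open subset. On $X(A,H)$, the spaces $\widehat A$ and $\widehat H$ generate invertible subsheaves $\cA$ and $\cH$ of $K$. The prime divisors of $X(A,H)$ that do not meet $U(A,H)$ are called \emph{boundary divisors}.
\end{parrafo}

\begin{parrafo}\label{systems}
For $i\in\{0,1,\dots,d+1,\infty\}$ we define a smooth scheme $Y_i$ and a system of equations $(\mathrm S_i)$ on $Y_i$, linear in $T$. Each system includes the $d-1$ equations
\begin{equation}\label{curve}
g=h_1=\dots=h_{d-2}=0 .
\end{equation}
For $0\le i\le d$ we take $Y_i=U(A,H)$ and add one equation:
\[
(\mathrm S_0)\ \ g'=0;\qquad (\mathrm S_i)\ \ h_i'=0\quad(1\le i\le d-1);\qquad(\mathrm S_d)\ \ \partial_xg=0 .
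\]
Next, $Y_{d+1}=U(A,H)\times\PP^{d-2}\times\PP^1$. For $\xi\in\PP^{d-2}$ and $c\in\PP^1$, write $\partial_\xi=\sum\xi_j\partial_{y_j}$ and $h^c=c_0h_{d-1}+c_1h_{d-1}'$. We add
\[
(\mathrm S_{d+1})\qquad\partial_\xi h_1=\dots=\partial_\xi h_{d-2}=0,\qquad h^c=\partial_\xi h^c=0 .
\]
Finally, $Y_\infty$ is the smooth locus of the union of the boundary divisors. The system $(\mathrm S_\infty)$ is just \eqref{curve}, read as a section of $\cA\oplus\cH^{\oplus(d-2)}$.

Each system is a section of a bundle of rank $\dim Y_i\le2d-1$, and $\cT(A,H)$ generates this bundle. For the equations involving derivatives, this is because we have included the multiples by $x$ and by the $y_j$. We let $n_i(A,H)$ be the total length of the zeros of $(\mathrm S_i)$ for general $T$. General members of systems without base points meet a given subvariety properly. Hence
\[
n_0=\cA^2\cdot\cH^{d-2},\qquad n_1=\dots=n_{d-1}=\cA\cdot\cH^{d-1},\qquad n_\infty=\sum_E\cA\cdot\cH^{d-2}\cdot E,
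\]
where $E$ runs through the boundary divisors. We set
\[
\Phi(A,H):=n_\infty(A,H)+2\sum_{i=0}^{d+1}n_i(A,H).
\]
\end{parrafo}

\begin{parrafo}\label{subpairs}
A \emph{subpair} of $(A,H)$ is a pair $(A',H')$ with $A'\subset A$ and $H'\subset H$. Its \emph{codimension} is $\dim A/A'+\dim H/H'$. For $i\neq\infty$, let $Y_i'\subset Y_i$ be the part over $U(A',H')$. Let $Y_\infty'\subset Y_\infty$ be the open set where $\widehat{A'}$ and $\widehat{H'}$ generate $\cA$ and $\cH$. Then $\cT(A',H')$ generates the bundle of $(\mathrm S_i)$ on $Y_i'$.

Let $n_i'$ be the total length of the zeros of $(\mathrm S_i)$ on $Y_i'$ for general $T\in\cT(A',H')$. By semicontinuity, $n_i'\le n_i:=n_i(A,H)$. We have $n_i'=n_i(A',H')$ for $i\ne\infty$. This can fail for $i=\infty$, because a subpair may have new boundary divisors. The next lemma bounds their contribution.
\end{parrafo}

\begin{lemma}\label{lem:compare}
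For every subpair, $\sum_i(n_i-n_i')\le\Phi(A,H)-\Phi(A',H')$, where the sum includes $i=\infty$.
\end{lemma}

\begin{proof}
It suffices to prove that
\begin{equation}\label{newboundary}
n_\infty(A',H')\le n_\infty'+(n_0-n_0')+(n_1-n_1').
\end{equation}
Let $N\subset X(A,H)$ be the open set where $\widehat{A'}$ and $\widehat{H'}$ generate $\cA$ and $\cH$. It maps to $X(A',H')$, and $N\cap U(A,H)=U(A',H')$. Choose a normal projective model dominating $X(A,H)$ and $X(A',H')$. On it, write $\cA=\cA'+M_A$ and $\cH=\cH'+M_H$, where $M_A$ and $M_H$ are effective Cartier divisors. The support of $M_A+M_H$ is the inverse image of the complement of $N$.

Let $E'$ be a boundary divisor of $X(A',H')$. Suppose that its strict transform is not in the support of $M_A+M_H$. Then the generic point of the strict transform maps into $N$, and its image there maps to the generic point of $E'$. So this image is the generic point of a prime divisor $E$ of $X(A,H)$, birational to $E'$. Since $N\cap U(A,H)=U(A',H')$, it is a boundary divisor. The number $\cA'\cdot\cH'^{\,d-2}\cdot E'$ can be computed with general sections on any dense open subset of $E'$, so it equals the contribution of $E$ to $n_\infty'$. These divisors $E'$ therefore contribute at most $n'_\infty$ in total.

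The classes $\cA,\cA',\cH,\cH'$ are nef. So the remaining divisors $E'$ contribute at most
\[
\cA'\cdot\cH'^{\,d-2}\cdot(M_A+M_H)=(\cA\cdot\cA'\cdot\cH'^{\,d-2}-n_0')+(\cA'\cdot\cH\cdot\cH'^{\,d-2}-n_1').
\]
Replacing the primed classes by the unprimed ones, one at a time, can only increase the two intersection numbers on the right. This proves \eqref{newboundary}.
\end{proof}

\subsection{An Extremal Pair}

The next lemma carries out the count of Example \ref{ex:count}.

\begin{lemma}\label{lem:extremal}
There is a pair $(A,H)$, with $\dim A,\dim H>32d^4$, such that $n_i'>n_i-p$ for all $i$ and for every subpair of codimension at most $32d^4$.
\end{lemma}

\begin{proof}
For a large integer $l$, put $m=\lceil lp^{-1/d}\rceil\le l$ and
\[
A_*=H^0(X,mL),\qquad H_*=H^0(V,lL_0).
\]
All asymptotic estimates refer to $l\to\infty$. Both dimensions are asymptotic to
\[
N:=\frac{l^dv}{p\,d!}.
\]

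We estimate $\Phi(A_*,H_*)$. Both systems are free of base points. So $U(A_*,H_*)=U$, the model $X(A_*,H_*)$ does not depend on $l$, and $\cA-mL$ and $\cH-lL$ are fixed classes. Hence $n_\infty=O(l^{d-1})$.

A derivation of $K$ lowers the order along a fixed prime divisor by a bounded amount. So there is an integer $e$, independent of $l$, such that the functions in $\widehat{A_*}$ and their first partial derivatives are sections of $m_1L$, where $m_1=m+e$. Likewise those in $\widehat{H_*}$ and their derivatives are sections of $l_1L$, where $l_1=l+e$. The total length of the isolated zeros on the smooth locus of a section of a globally generated bundle is bounded by its top Chern number. This gives
\[
n_i\le m_1l_1^{d-1}v\qquad(0\le i\le d).
\]
On $X\times\PP^{d-2}\times\PP^1$, with hyperplane classes $\zeta_1,\zeta_2$ from the last two factors, it gives
\[
n_{d+1}\le m_1L\cdot(l_1L)^{d-2}\cdot(l_1L+\zeta_1)^{d-2}\cdot(l_1L+\zeta_2)\cdot(l_1L+\zeta_1+\zeta_2)=d\,m_1l_1^{d-1}v .
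\]
Since $2(2d+1)\le5d$, we obtain
\[
\Phi(A_*,H_*)\le\Big(\frac56+o(1)\Big)\beta N,\qquad\text{where }\beta:=6d\cdot d!\cdot p^{1-1/d}.
\]

Among the subpairs of $(A_*,H_*)$, choose $(A,H)$ minimizing
\[
\Phi(A,H)+\beta\operatorname{codim}(A,H).
\]
The minimum exists because $\Phi$ takes nonnegative integer values. Comparison with $(A_*,H_*)$ shows that the codimension of $(A,H)$ is at most $(5/6+o(1))N$. So $\dim A$ and $\dim H$ exceed $32d^4$ for large $l$. For a subpair $(A',H')$ of $(A,H)$ of codimension at most $32d^4$, minimality gives
\[
\Phi(A,H)-\Phi(A',H')\le32d^4\beta=192\,d^5\,d!\,p^{1-1/d}<p,
\]
where the last inequality follows from $p>c(d)$. Now apply Lemma \ref{lem:compare}, in which every term $n_i-n_i'$ is nonnegative.
\end{proof}

We fix such a pair and write $\cT=\cT(A,H)$. Let $\sigma_i(T)$ denote the number of simple zeros of $(\mathrm S_i)$ on $Y_i$.

\begin{proposition}\label{prop:codim}
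For every $i$ we have $\sigma_i(\cT)=n_i$, and the closed set
\[
Z_i:=\{T\in\cT:\sigma_i(T)\le n_i-p\}
\]
has codimension greater than $4d$.
\end{proposition}

\begin{proof}
Let $r=\dim Y_i\le2d-1$. We first note that a subspace of codimension $j$ in $\cT$ contains $\cT(A',H')$ for subspaces $A'\subset A$ and $H'\subset H$ of total codimension at most $2d^2j$. Indeed, each linear form on $\cT$ imposes at most $4$ conditions on $A$ and $d(2d-2)$ on $H$. The same holds for any subpair in place of $(A,H)$. Moreover,
\begin{equation}\label{budget}
2d^2(8rd+r)<32d^4 .
\end{equation}

We claim that if $(A',H')$ has codimension at most $2d^2\cdot8rd$, then the zeros on $Y_i'$ of a general element of $\cT'=\cT(A',H')$ are simple. Suppose not. By \ref{zeros}, there are a component of $Y_i'$ and a dense open subset of $\cT'$ with the following property: each element of this open set has zeros of total length $n_i'$ on $Y_i'$, some of them lie on the given component, and each of these has length at least $p$. Let $y$ be such a zero of one element, and let $\cT'_y\subset\cT'$ be the subspace of elements for which $y$ is a zero. It has codimension $r$ and meets the open set.

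For a general element of $\cT_y'$, the isolated zeros on $Y_i'\setminus\{y\}$ have total length at most $n_i'-p$. By semicontinuity, this holds for every element of $\cT_y'$. Choose a subpair $(A'',H'')$ of $(A',H')$, of codimension at most $2d^2r$, with $\cT(A'',H'')\subset\cT'_y$. This space generates the bundle on $Y_i''$, so $Y_i''\subset Y_i'\setminus\{y\}$. Hence $n_i''\le n_i-p$. In view of \eqref{budget}, this contradicts Lemma \ref{lem:extremal}. The claim follows, and for $(A',H')=(A,H)$ it gives $\sigma_i(\cT)=n_i$.

Now let $S\subset\cT$ be irreducible and closed, of codimension at most $4d$. Proposition \ref{prop:linear} gives a subspace $\Lambda$ of codimension at most $8rd$ with $\sigma_i(\Lambda)\le\sigma_i(S)$. It contains $\cT(A',H')$ for a subpair to which the claim applies. Therefore
\[
\sigma_i(S)\ge\sigma_i(\Lambda)\ge\sigma_i(\cT(A',H'))\ge n_i'>n_i-p ,
\]
and $S$ is not contained in $Z_i$.
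\end{proof}

\subsection{Construction of the Fibration}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
The group $\mathbf G=\mathrm{GL}_2^{\,d}$ acts on $\cT$ by linear substitutions in the $d$ couples $(g,g')$, $(h_j,h_j')$. It has dimension $4d$. A general $T\in\cT$ has the following properties.
\begin{enumerate}[(i)]
\item The orbit $\mathbf GT$ meets none of the sets $Z_i$.
\item Each system $(\mathrm S_i)$ has exactly $n_i$ zeros, all simple.
\item The zero set of \eqref{curve} in $X(A,H)$ lies in $U(A,H)\cup Y_\infty$, and it contains no common zero of the sections $h_{d-1},h'_{d-1}$ of $\cH$.
\item The functions $t_0=g/g'$ and $t_j=h_j/h_j'$ $(1\le j\le d-1)$ have linearly independent differentials.
\end{enumerate}
Properties (i) and (ii) follow from Proposition \ref{prop:codim}. Property (iii) holds because $\widehat A$ and $\widehat H$ generate $\cA$ and $\cH$, and the complement of $U(A,H)\cup Y_\infty$ has dimension at most $d-2$. Property (iv) is open, and it holds for $T=(xa,a,y_1b,b,\dots,y_{d-1}b,b)$ with nonzero $a\in A$ and $b\in H$.

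Fix such a $T$. Then $t_0,\dots,t_{d-1}$ is a separating transcendence basis of $K$, and $t_1,\dots,t_{d-1}\in K_0$. The factors of $B\times\PP^1$ parametrize the members of the $d$ pencils $\langle g,g'\rangle$, $\langle h_j,h_j'\rangle$.

For $i\ne d-1$, let $I_i\subset Y_i\times B$ be defined by $(\mathrm S_i)$, with $g,h_1,\dots,h_{d-2}$ replaced by the members that a point of $B$ selects. If two equations come from one of these pencils, they are to be read as the equations of its base locus. Let $I_{d-1}\subset U(A,H)\times(B\times\PP^1)$ be defined by the selected members of all $d$ pencils.

Every closed fiber of $I_i$ over its parameter space is the zero scheme of $(\mathrm S_i)$ for some element of $\mathbf GT$. By (i), it has more than $n_i-p$ simple zeros, and $I_i$ is \'etale over the parameter space at these points. Properties (ii) and (iii) hold on a dense open subset of $\cT$, which we may assume contains $T$. So they hold for a general element of $\mathbf GT$. It follows that the generic fiber of $I_i$ is \'etale of degree $n_i$, and that (iii) holds over the generic point of $B$. By Lemma \ref{lem:tame}, the residue fields of the generic fiber of each $I_i$ are tame. The field $K$ is one of these residue fields for $i=d-1$, which proves (1).

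Let $W\subset U(A,H)$ be the open set where no pencil has a base point and the map $(t_0,\dots,t_{d-1})$ to $B\times\PP^1$ is \'etale. By Zariski's main theorem, $W$ is open in the normalization $\widetilde X$ of $B\times\PP^1$ in $K$. Let $\Omega$ be the complement of the image of $\widetilde X\setminus W$. Then (2) holds.

To prove (3), let $Q$ be a point of $\PP^1_{k(B)}$ outside $\Omega$. It is the image of a closed point of the normal curve $\widetilde X_{k(B)}$ that does not lie in $W$. The valuation of this point has a center $z$ on $X(A,H)_{k(B)}$. The point $z$ satisfies \eqref{curve} for the generic members of the first $d-1$ pencils, and it does not lie over $W$. By (iii), the map $t_{d-1}$ is defined at $z$, so $\kappa(Q)\subset\kappa(z)$. It is therefore enough to show that $z$ is the image of a point of the generic fiber of some $I_i$ with $i\ne d-1$.

If $z$ does not lie over $U(A,H)$, this holds with $i=\infty$, by (iii). If $z$ lies over $U(A,H)$ and is a base point of one of the first $d-1$ pencils, it holds with some $i\le d-2$. In the remaining case the map $(t_0,\dots,t_{d-1})$ is defined at $z$ but is not \'etale there. Write $g,h_1,\dots,h_{d-2},h^c$ for the members of the $d$ pencils through $z$. Their Jacobian determinant vanishes at $z$. Since $\partial_x$ annihilates $\widehat H$, this determinant equals
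\[
\partial_xg\cdot\det\frac{\partial(h_1,\dots,h_{d-2},h^c)}{\partial(y_1,\dots,y_{d-1})}.
\]
If the first factor vanishes, $z$ is a zero of $(\mathrm S_d)$. If the second vanishes, $z$ is the image of a zero $(z,\xi,c)$ of $(\mathrm S_{d+1})$. This proves (3).
\end{proof}

\section{Normal Forms and Reduction of the Multiplicity}\label{sec:proofs}

We first complete the induction for vector fields. We then pass to the quotient by the vector field, where the normal form of the function appears.

\subsection{Reduction of $p$-Closed Vector Fields}

\begin{proposition}\label{prop:resolvable}
If $K$ has dimension $d$ and $p>c(d)$, then every nonzero $p$-closed derivation $D$ of $K$ is resolvable.
\end{proposition}

\begin{proof}
For $d=1$ we take the smooth projective model, on which every nonzero fractional ideal is invertible. Let $d\ge2$, let $U$ be a model of $K$, and apply Theorem \ref{thm:tower}. Since $D$ annihilates $t_1,\dots,t_{d-1}$, it is proportional to $\partial/\partial t_0$, and we may assume that $D=\partial/\partial t_0$. This derivation preserves $k(B)$, and its restriction to $k(B)$ is nonzero and $p$-closed. As $c(d)\ge c(d-1)$, the restriction is resolvable by induction.

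Proposition \ref{prop:ruled} gives a projective snc pair, with interior in $\Omega$, on which $\partial/\partial t_0$ is log nonsingular. By (T3), its normalization in $K$ is toroidal and log \'etale over it. On this normalization $D$ is log nonsingular, and the interior is open in $U$. We finish with (T2).
\end{proof}

\begin{lemma}\label{lem:linearize}
Let $D$ be $p$-closed and log nonsingular on an snc pair $(X,E)$, and let $P\in X$ be a closed point. After multiplying $D$ by a rational function, there are \'etale coordinates $z_1,\dots,z_d\in\cO_{X,P}$, among them equations of the components of $E$ through $P$, such that
\[
Dz_i=\lambda_iz_i,\qquad\lambda_i\in\mathbb F_p,\quad\lambda_1=1,
\]
and one of the following holds:
\begin{enumerate}[(1)]
\item $z_1$ is a unit, and $\lambda_2=\dots=\lambda_d=0$;
\item all $z_i$ vanish at $P$, and $z_1$ is an equation of a component of $E$.
\end{enumerate}
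\end{lemma}

\begin{proof}
Write $(R,\m)=\cO_{X,P}$, and scale $D$ so that $\cC(D)_P=R$. If $D(R)\not\subset\m$, choose a unit $z_1$ such that $Dz_1$ is a unit. If $D(R)\subset\m$, then $Dz_1/z_1$ is a unit for the equation $z_1$ of some component of $E$. In both cases, multiply $D$ by a unit so that $Dz_1=z_1$. As $D^p$ is proportional to $D$, we get $D^p=D$. So $R=\bigoplus_{j\in\mathbb F_p}R_j$ is graded by the eigenvalues of $D$. The ideals of the components of $E$ are stable under $D$, hence graded, and each is generated by an eigenvector.

If $D(R)\subset\m$, then $\m$ is graded too. We complete the equations of the components to a regular system of parameters made of eigenvectors, and obtain (2). In the other case $R_j=z_1^jR_0$. So the equations of the components can be chosen in $R_0$, and $\m$ is generated by $z_1-z_1(P)$ and $\m\cap R_0$. This gives (1).
\end{proof}

\begin{remark}
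Theorem \ref{thm:fields} follows from Proposition \ref{prop:resolvable}, Remark \ref{domination} and Lemma \ref{lem:linearize}.
\end{remark}

\subsection{Passage to the Quotient}

The quotient by a log nonsingular derivation need not be toroidal with respect to the image of the boundary. In case (2) of Lemma \ref{lem:linearize}, a coordinate that does not belong to $E$ may have a nonzero eigenvalue. One further blowup corrects this.

\begin{proposition}\label{prop:quotient}
Let $K$ have dimension $d$, assume $p>c(d)$, let $f\in K\setminus K^p$, and let $U$ be a normal model of $K$. There is a projective toroidal pair, with interior open in $U$, that satisfies the following condition:
\begin{itemize}
\item[(J)] at each closed point there is a monomial $\varphi$ such that $K^p(\varphi)=K^p(f)$ and $\dlog\varphi$ is part of a basis of the logarithmic differentials.
\end{itemize}
\end{proposition}

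\begin{proof}
Let $K_1=K(f^{1/p})$, and let $D$ be a nonzero $K$-derivation of $K_1$. It is $p$-closed, with kernel $K$. By Proposition \ref{prop:resolvable}, it is log nonsingular on a projective snc pair $(X_1,E_1)$ whose interior is open in the normalization of $U$ in $K_1$. Let $V_1$ be the normal projective variety with the same underlying space as $X_1$ and with structure sheaf $\cO_{X_1}\cap K$. Then $V_1\setminus E_1$ is open in $U$.

Fix a basis of $K_1$ over $K$. The determinants of $p$-tuples of local sections of $\cO_{X_1}$ generate a fractional ideal $\mathcal N$ on $V_1$. Let $V_2$ be its normalized blowup, and let $E_2$ be the inverse image of $E_1$. We show that $(V_2,E_2)$ has the required properties.

Fix a closed point $P\in X_1$, with coordinates as in Lemma \ref{lem:linearize}, and put $R=\cO_{X_1,P}$. For $\alpha\in\mathbb Z^d$, call $\lambda(\alpha)=\sum\lambda_i\alpha_i\in\mathbb F_p$ its weight. The $z_i$ form a $p$-basis of $R$, so the eigenspace $R_j$ is spanned over $R^p$ by the $z^\alpha$ with $\alpha\in\mathbb N^d$ of weight $j$. Thus near $P$ the variety $V_1$ is \'etale over the toric variety of the monoid $\{\alpha\in\mathbb N^d:\lambda(\alpha)=0\}$. Up to a factor in $K^*$, we have $\mathcal N_P=\prod_{j=0}^{p-1}z_1^{-j}R_j$. We put $\varphi=z_1^p$. Since $K_1=K(z_1)$, we have $K^p(\varphi)=K_1^p=K^p(f)$.

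In case (1) of the lemma, $\mathcal N$ is invertible at $P$, and $V_1$ is smooth there with coordinates $\varphi,z_2,\dots,z_d$. The boundary has normal crossings, and (J) holds. This case includes all points outside $E_1$, so $V_2\to V_1$ is an isomorphism over $V_1\setminus E_1$.

In case (2), let $P_2\in V_2$ be a closed point over $P$. At $P_2$, each module $R_j\cO_{V_2}$ is invertible, hence generated by some $z^{\mu_j}$ with $\mu_j\in\mathbb N^d$ of weight $j$. We take $\mu_0=0$. Near $P_2$, the variety $V_2$ is \'etale over the normalization of $\Spec k[Q]$, where $Q$ is the monoid generated by
\[
\alpha-\mu_{\lambda(\alpha)},\qquad\alpha\in\mathbb N^d .
\]
Let $I$ be the set of indices $i$ such that $\{z_i=0\}$ is not a component of $E_1$ and its strict transform passes through $P_2$. Note that $1\notin I$. For $i\in I$, every element of $Q$ has nonnegative $i$-th entry. Let $e_1,\dots,e_d$ be the standard basis. Since $je_1-\mu_j\in Q$ for $0\le j<p$, all the $\mu_j$ have zero entries in the positions of $I$.

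For $i\in I$, put $\varepsilon_i=e_i-\mu_{\lambda_i}\in Q$. Given $\alpha\in\mathbb N^d$, the vector $\alpha-\sum_{i\in I}\alpha_i\varepsilon_i$ lies in $\mathbb N^d$, has the same weight as $\alpha$, and has zero entries in the positions of $I$. Consequently
\[
Q=Q'\oplus\bigoplus_{i\in I}\mathbb N\varepsilon_i ,
\]
where $Q'$ consists of the elements of $Q$ with zero entries in the positions of $I$. The chart is thus the product of $\Aff^I$ with the normalization of $\Spec k[Q']$. The coordinate hyperplanes of $\Aff^I$ correspond to the strict transforms of the $\{z_i=0\}$, $i\in I$.

Every other toric divisor through $P_2$ is exceptional or is the strict transform of a component of $E_1$, so it lies in $E_2$. Conversely, $E_2$ is the zero set of the product of the $z_i^p$ belonging to $E_1$, and the exponent of this product is in $Q'$. Hence near $P_2$ the set $E_2$ is exactly the inverse image of the toric boundary of the second factor, and $(V_2,E_2)$ is toroidal.

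The logarithmic differentials at $P_2$ contain $Q'^{\,\mathrm{gp}}\otimes\cO_{V_2,P_2}$ as a direct summand. The exponent $pe_1$ of $\varphi$ lies in $Q'$. It is not divisible by $p$ in $Q'^{\,\mathrm{gp}}$, because $e_1$ has nonzero weight. So $\dlog\varphi$ is part of a basis, and (J) holds.
\end{proof}

\subsection{The Normal Form and the Multiplicity}

\begin{proof}[Proof of Theorem \ref{thm:giraud}]
Choose $U\subset V\setminus Z$ as in Remark \ref{domination}, so small that it is smooth, $f$ is regular on it, and $df$ has no zero on it. Condition (J) is preserved by monomial blowups, since they are log \'etale. So Proposition \ref{prop:quotient} and Remark \ref{domination} give an snc modification $(V',E)$ of $(V,Z)$ that satisfies (J) and has $V'\setminus E\subset U$.

We show that any such modification satisfies (1). At a closed point $P$, the form $df$ is a multiple of $\dlog\varphi$, because $f\in k(V)^p(\varphi)$. So $\cC(df)$ is invertible. It is trivial outside $E$, and therefore
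\[
\cC(df)=\prod_H\mathcal I(H)^{a_H},
\]
where $H$ runs through the components of $E$. Let $x^a=x_1^{a_1}\cdots x_r^{a_r}$ be its generator at $P$.

Complete $x_1,\dots,x_r$ to a regular system of parameters, and expand $f=\sum c_\alpha^px^\alpha$, with $\alpha\in\{0,\dots,p-1\}^d$ and $c_\alpha\in k(V)$. The terms are joint eigenvectors of the operators $x_i\partial/\partial x_i$, $1\le i\le d$, with distinct eigenvalues. So each term with $\alpha\ne0$ is obtained by applying to $f$ a polynomial in these operators without constant term. The operators preserve $x^a\cO_{V',P}$ and send $f$ into it. Hence
\[
f=u^p+x^aw,\qquad u=c_0,\quad w\in\cO_{V',P}.
\]
If $f$ is regular at $P$, then so are the $c_\alpha$, and all $a_i\ge0$.

Differentiating, we get
\begin{equation}\label{residues}
dw+w\sum_{i=1}^ra_i\dlog x_i=\epsilon\dlog\varphi
\end{equation}
for a unit $\epsilon$. Suppose that some $a_i$ is prime to $p$. The function $w$ is not divisible by $x_i$, since otherwise the left side of \eqref{residues} would be divisible by $x_i$ as a logarithmic form. The residue of $\dlog\varphi$ along $x_i=0$ is a constant. Taking residues in \eqref{residues}, we see that this constant is nonzero and that $w$ is a unit. This is case (a).

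Suppose instead that all $a_i$ are divisible by $p$. Then \eqref{residues} shows that $x_1,\dots,x_r,w-w(P)$ is part of a regular system of parameters. We absorb the $p$-th power $w(P)x^a$ into $u^p$ and obtain case (b).

It remains to achieve (2), which we do by the usual procedure for the monomial case. We blow up strata, meaning connected components of intersections of components of $E$. These blowups are monomial, so they preserve (J), and hence (1). Let $b_H$ be the remainder of $a_H$ modulo $p$. For a stratum $S$, set $b(S)=\sum_{H\supset S}b_H$.

Suppose that some stratum has $b(S)\ge p$. Let $s\geq2$ be the least codimension of such a stratum, and blow up a stratum $S$ of codimension $s$ with $b(S)$ maximal. By the minimality of $s$, we have $0\le b(S)-p<b_H$ for every $H\supset S$. Since $\cC(df)$ pulls back, the exceptional divisor has remainder $b(S)-p$.

A stratum inside the exceptional divisor is not contained in the strict transform of at least one $H\supset S$. Replacing the exceptional divisor by this $H$, we find an old stratum of the same codimension with a larger value of $b$. The other strata are strict transforms of old ones and keep their values. So the strata of codimension less than $s$ still have $b<p$. In codimension $s$, either the maximum of $b$ drops or fewer strata attain it. As $s\le d$, the process ends, and then (2) holds.
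\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The extension $k(X)/k(V)$ is purely inseparable and nontrivial. So there is $f\in k(V)\setminus k(V)^p$ with $f^{1/p}\in k(X)$. Take $V'$ as in Theorem \ref{thm:giraud}. At a closed point $P$, the function
\[
f_P:=x_1^{b_1}\cdots x_r^{b_r}w
\]
is the quotient of $f-u^p$ by a $p$-th power, so $f_P^{1/p}\in k(X)$. Its order $\nu$ at $P$ satisfies $1\le\nu\le p-1$. Thus $S=\cO_{V',P}[T]/(T^p-f_P)$ is a local domain of multiplicity $\nu$. The local ring $S'$ of $X'$ at the unique point over $P$ is a finite $S$-algebra of rank $n/p$, and both rings have residue field $k$. Therefore
\[
e(S')\le e(\m_SS')=\frac np\,\nu\le n\Big(1-\frac1p\Big).
\]
The set $F_n(X')$ is closed by \cite[Theorem 1.1]{SV} and has no closed point, so it is empty.
\end{proof}

We close by restating the result for $q=p$ in the language of modules used in \cite{SV}. Here no normalization is needed.

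\begin{corollary}
In Theorem \ref{thm:giraud}, assume that $f$ is regular on $V$. Let $\Lambda$ be the set of components of $E$, let $a_H$ be their exponents, and put
\[
\mathscr M=\cO_{V'}^p\cdot f,\qquad\mathcal L=\prod_{H\in\Lambda}\mathcal I(H)^{\lfloor a_H/p\rfloor}.
\]
\begin{enumerate}[(1)]
\item For $1\le i\le p-1$, the ideal $\mathit{Diff}^{\,i}_{V',\Lambda,+}(\mathscr M)$, obtained from the logarithmic differential operators of order at most $i$ that annihilate $1$, equals $\prod_H\mathcal I(H)^{a_H}$.
\item The conductor $\mathscr M_{\mathcal L}=\big((\cO_{V'}^p+\mathscr M):F\mathcal L\big)$, where $F$ is Frobenius, satisfies $\operatorname{Sing}(\mathscr M_{\mathcal L},1)=\emptyset$. That is, the covering it defines has no point of multiplicity $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
The logarithmic derivations already generate $\cC(df)=\prod\mathcal I(H)^{a_H}$. Conversely, the operators in (1) are $\cO_{V'}^p$-linear, annihilate $u^p$, and preserve each ideal $\mathcal I(H)^{a_H}$. This proves (1). At a closed point $P$, the module $\mathscr M_{\mathcal L}$ contains $f_P$, whose order lies between $1$ and $p-1$. So it is not contained in $\cO_{V',P}^p+\m_P^p$, and (2) follows from \cite[Theorem 1.12]{SV}.
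\end{proof}

\end{document}
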